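# Optimal concentration for log-concave measures, up to a logarithm

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mu$ be an isotropic log-concave measure on $\mathbb R^n$. We prove that every set of measure $e^{-p}$ has a translate, by a vector of Cramér cost at most $2p$, whose Euclidean neighbourhood of radius $C\sqrt{p\log n}$ has measure at least $3/4$. The factor $\sqrt{\log n}$ is necessary. We deduce the optimal concentration and infimum convolution inequalities conjectured by Latała and Wojtaszczyk, and the corresponding modified log-Sobolev inequality, with constant $C(\log n)^{2/3}$. The previous general bounds were polynomial in $n$.

## 1. Introduction

Barthe and Kolesnikov [BK] study which variant of the log-Sobolev inequality is the right one for a measure with given tails. They show that, under a convexity assumption, integrability of $e^{\varepsilon|x|^\alpha}$ yields the expected isoperimetric and modified log-Sobolev inequalities. Their constants depend on this integral, and hence on the dimension. Latała and Wojtaszczyk [LW] gave the question its strongest form: for a log-concave measure, the tails of *linear* functionals should determine all concentration properties.

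Let $X\sim\mu$ be a centered random vector in $\mathbb R^n$ with a log-concave density. Put $\Lambda(\theta)=\log\mathbb Ee^{\theta\cdot X}$, and let $\Lambda^*$ be its Legendre transform. For $p\ge1$, let $Z_p$ be the convex body with support function $\theta\mapsto\|\theta\cdot X\|_p$. The measure satisfies $\mathrm{CI}(\beta)$ if
$$1-\mu(A+\beta Z_p)\le e^{-p}(1-\mu(A))\qquad\text{whenever }\mu(A)\ge\tfrac12,\ p\ge2 .$$
A symmetric $\mu$ satisfies $\mathrm{IC}(\beta)$ if, for all bounded measurable $f$,
$$\int e^{Qf}d\mu\int e^{-f}d\mu\le1,\qquad Qf(x)=\inf_y\Big\{f(y)+\Lambda^*\Big(\frac{x-y}\beta\Big)\Big\}.$$
For symmetric $\mu$, the body $Z_p$ and the cost $\Lambda^*$ are the best possible up to a constant dilation. The conjecture of [LW] is that both properties then hold with a universal $\beta$. It implies the Kannan–Lovász–Simonovits (KLS) conjecture and the comparison of weak and strong moments.

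### Previous results

The conjecture holds for product measures and $\ell_p^n$ balls [LW]. To my knowledge, the best general bound is $\beta\le Cn^{5/12}$, due to Latała and Nayar [LN]. Their argument gives $Cn^{1/3}$ when combined with the KLS theorem. Three consequences of the conjecture have recently been addressed.

* The KLS conjecture was proved by Bizeul, Klartag and Lehec [BKL], using a criterion of Song and Zhang; see also [BaKa]. It covers bounded $p$.
* H. Zhang [Zh] proved the comparison of weak and strong moments of norms.
* Bizeul [Bi] conjectured a dimension-free log-Sobolev inequality for subgaussian log-concave measures, and asked about $\psi_\alpha$ tails. Bounds polynomial in $n$ are in [Bi, LZ]. A solution of the subgaussian case has been announced by OpenAI (see [LZ]).

Of these, only the KLS theorem is used below.

### New results

Throughout, $\ell=\log(en)$, and $c,C,C_1,\dots$ are positive universal constants.

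**Theorem 1.** *Let $\mu$ be isotropic and log-concave on $\mathbb R^n$, let $p\ge1$, and let $A$ be a Borel set with $\mu(A)\ge e^{-p}$. There is $z\in\mathbb R^n$ with $\Lambda^*(z)\le2p$, and hence $z\in CZ_p$, such that*
$$\mu\big\{x:\ \operatorname{dist}(x+z,A)\le C\sqrt{p\ell}\,\big\}\ge\tfrac34 .$$

Thus a single translation accounts for all non-Gaussian behaviour beyond the scale $\sqrt{p\ell}$. The factor $\sqrt\ell$ cannot be improved, even if $2p$ is replaced by any fixed multiple of $p$ (Section 7).

**Theorem 2.** *Every centered log-concave $\mu$ on $\mathbb R^n$ satisfies $\mathrm{CI}(C\ell^{2/3})$. If $\mu$ is symmetric, it satisfies $\mathrm{IC}(C\ell^{2/3})$. If moreover its density is smooth and positive, then for all smooth, bounded, Lipschitz $f$,*
$$\operatorname{Ent}_\mu(e^f)\le\int\Lambda\big(C\ell^{2/3}\nabla f\big)\,e^f\,d\mu .$$

**Corollary 3.** *Let $X$ be centered and log-concave in $\mathbb R^n$, and let $F$ be $1$-Lipschitz for an arbitrary norm $\|\cdot\|$. Put $\sigma_p=\sup_{\|\theta\|_*\le1}\|\theta\cdot X\|_p$. For $p\ge2$,*
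$$\|F(X)-\mathbb EF(X)\|_p\le C\min\big\{\sigma_p+\sigma_2\sqrt{p\ell},\ \ell^{2/3}\sigma_p\big\}.$$
*If, for the Euclidean norm and some $\alpha\in[1,2]$, one has $\sigma_p\le Kp^{1/\alpha}$ for all $p\ge2$, then the isoperimetric profile satisfies*
$$\mathcal I_\mu(t)\ge\frac c{K\ell^{1-1/\alpha}}\;t\log^{1-1/\alpha}\frac1t,\qquad 0<t\le\tfrac12 .$$

The last inequality is the one from which [BK, Corollary 3.2] derives $F$-Sobolev and modified log-Sobolev inequalities. I do not remove the logarithm from Theorem 2, so the conjecture with a universal constant is not settled here.

### Method

We show that if Theorem 1 holds with radius $\beta\sqrt p$, where $\beta\gg\sqrt\ell$, then it holds with radius $\beta\sqrt p/2$. We smooth a Lipschitz function by averaging it over Gaussian posteriors. Locally, the gradient of the smoothed function varies essentially within a subspace of dimension $O(p)$. The hypothesis with constant $\beta$ gives a data processing inequality, which turns this local fact into a global one: the gradient can be predicted from $O(p)$ nats of information. Given that information, the function behaves like a linear functional.

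Several tools are borrowed. Stochastic localization is due to Eldan [El], and the covariance estimate that opens the proof of Lemma 4 is standard [KL]. Posterior averaging was studied in [KP]. The Markov chain in Lemma 5 is the proximal sampler of [LST]. The link between functional inequalities and data processing in the Gaussian channel is developed in [KO, LZ].

## 2. Preliminaries

Fix $n$. Call $\mu$ *admissible* if it is isotropic and log-concave on $\mathbb R^d$ for some $1\le d\le n$. Unless stated otherwise, $\mu$ is admissible and $X\sim\mu$.

We write $B$ for the Euclidean unit ball, $|\cdot|$ for the Euclidean or Hilbert–Schmidt norm, and $b(\nu)$ for the barycenter of $\nu$. The letters $G,G_0,G_1,\dots$ denote standard Gaussian vectors, independent of one another and of the variables introduced before them. The Gaussian measure with covariance $s\,\mathrm{Id}$ is $\gamma_s$. Relative entropy is $D(\nu\|\mu)$, mutual information is $I$, and $J(\nu\|\mu)=\int|\nabla\log\frac{d\nu}{d\mu}|^2d\nu$.

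**Moments.** Borell's lemma gives
$$Z_p\subset Z_q\subset C(q/p)Z_p\qquad(1\le p\le q).\tag{2.1}$$
Put
$$\mathcal C_p=\{\Lambda^*\le p\},\qquad \mathcal K_p=\{\theta:\|\theta\cdot X\|_p\le p\}=pZ_p^\circ .$$
Expanding the exponential and using (2.1), we find $c_0>0$ such that
$$\Lambda(c_0\theta)\le p\qquad(\theta\in\mathcal K_p,\ p\ge1).\tag{2.2}$$
The variational formula for entropy and (2.2) give
$$\Lambda^*(b(\nu))\le D(\nu\|\mu),\qquad\|z\|_{Z_p}\le C\big(1+\Lambda^*(z)/p\big).\tag{2.3}$$
Since $Z_2=B$, both $\mathcal C_p$ and $\mathcal K_p$ lie in $CpB$ for $p\ge1$.

**The KLS theorem** [BKL, Theorem 1.1]. After an affine change of variables, it states that every log-concave $\nu$ with covariance $\Sigma$ satisfies
$$\operatorname{Var}_\nu h\le C_*\int\langle\Sigma\nabla h,\nabla h\rangle\,d\nu\tag{2.4}$$
with a universal $C_*$. In particular, if $\xi$ is centered and log-concave with covariance $\Sigma$, then for every matrix $M$,
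$$\operatorname{Var}\langle\xi,M\xi\rangle\le C|\Sigma^{1/2}M\Sigma^{1/2}|^2.\tag{2.5}$$

**Information.** We use the chain rule, data processing, and the following standard facts about random vectors $V,V'$ with finite second moments:
$$\mathbb E\,D(\operatorname{law}(V|Z)\|\rho)=I(V;Z)+D(\operatorname{law}V\|\rho),\tag{2.6}$$
$$D(\operatorname{law}V*\gamma_s\,\|\operatorname{law}V'*\gamma_s)\le\frac{\mathbb E|V-V'|^2}{2s},\tag{2.7}$$
and, for $Z=V+\sigma G$,
$$\frac{\mathbb E|V-\mathbb E[V|Z]|^2}{2\sigma^2}\le I(V;Z)\le\frac12\log\det\Big(\mathrm{Id}+\frac{\operatorname{Cov}V}{\sigma^2}\Big)\le\frac{\mathbb E|V|^2}{2\sigma^2}.\tag{2.8}$$
Inequality (2.7) follows from joint convexity of $D$. The first inequality in (2.8) follows from the I-MMSE formula [GSV], since the mean square error decreases with the signal-to-noise ratio.

**Gaussian observations.** Let $\mu$ be any log-concave measure and $s>0$. Write $\mu^s=\mu*\gamma_s$. The conditional law of $X$ given $X+\sqrt sG=y$ is
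$$\mu_y(dx)\propto e^{-|x-y|^2/2s}\mu(dx).$$
Denote its mean by $b(y)$ and its covariance by $\Sigma(y)$. By the Bakry–Émery criterion [BGL], $\mu_y$ satisfies the Poincaré inequality with constant $s$, so $\Sigma(y)\preceq s\,\mathrm{Id}$. It also satisfies
$$W_2^2(\rho,\mu_y)\le2sD(\rho\|\mu_y)\le s^2J(\rho\|\mu_y).\tag{2.9}$$
If $e^{-U}$ is the density of $\mu^s$, then
$$\nabla U(y)=\frac{y-b(y)}s,\qquad\nabla^2U(y)=\frac1s\Big(\mathrm{Id}-\frac{\Sigma(y)}s\Big).\tag{2.10}$$
For another probability measure $\nu$, define $\nu^s$ and $\nu_y$ in the same way. The chain rule and (2.9) give
$$\int D(\nu_y\|\mu_y)\,d\nu^s(y)\le\min\Big\{D(\nu\|\mu),\ \frac s2J(\nu\|\mu)\Big\}.\tag{2.11}$$
Since $\nabla\log\frac{d\nu^s}{d\mu^s}(y)=(b(\nu_y)-b(\mu_y))/s$, it follows from (2.9) and (2.11) that
$$J(\nu^s\|\mu^s)\le\frac2sD(\nu\|\mu).\tag{2.12}$$

## 3. The exceptional subspace

Let $\mathcal E(y)$ be the span of the eigenvectors of $\Sigma(y)$ with eigenvalues outside $[\frac14,4]$. Let $P(y)$ be the orthogonal projection onto $\mathcal E(y)^\perp$. Both depend on $s$.

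**Lemma 4.** *There is $C_1\ge\max(16,4C_*)$ with the following properties.*

*(a) If $s\ge C_1\ell$ and $\operatorname{law}Y_0\le2\mu^s$, then every random vector $Y_1$ satisfies*
$$\mathbb E\dim\mathcal E(Y_1)\le C\big(1+\mathbb E|Y_1-Y_0|^2/s\big).$$

*(b) If $\operatorname{law}X_0\le2\mu$, then every random variable $Z$ satisfies*
$$\mathbb E\big|\mathbb E[X_0|Z]\big|^2\le C\ell\,(1+I(X_0;Z)).$$

*Proof.* For a centered log-concave $\xi$ with covariance $\Sigma$, put $H_e=\mathbb E[(e\cdot\xi)\,\xi\otimes\xi]$. By (2.5) and Cauchy–Schwarz,
$$|\Sigma^{-1/2}H_e\Sigma^{-1/2}|\le C|\Sigma^{1/2}e|.\tag{3.1}$$

Observe the process $tX+B_t$, where $(B_t)$ is an independent Brownian motion. The conditional law of $X$ at time $t$ is $\mu_Y$, with $s=1/t$ and $Y=X+B_t/t$. Its mean and covariance satisfy [KL]
$$da_t=\Sigma_t\,dW_t,\qquad d\Sigma_t=\sum_iH_{e_i}\,dW^i_t-\Sigma_t^2\,dt,$$
where $W$ is a Brownian motion and $H$ is computed for the conditional law.

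Let $T$ be the first time an eigenvalue of $\Sigma_t$ leaves $(\frac12,2)$. Before $T$, symmetry of the third moment tensor and (3.1) give
$$\Big\langle\sum_iH_{e_i}^2\,e,e\Big\rangle=|H_e|^2\le C|e|^2 .$$
By Itô's formula, the martingale part $M_t$ of $\Sigma_{t\wedge T}$ therefore satisfies $\mathbb E\operatorname{tr}e^{\lambda M_t}\le ne^{C\lambda^2t}$ for all real $\lambda$. If $T\le t\le\frac1{16}$, then $\|M_t\|_{op}\ge\frac12-4t\ge\frac14$. Hence, for $C_1$ large,
$$\mathbb P(T\le t)\le2ne^{-c/t}\le\frac1{4n}\qquad\text{when }t\le\frac1{C_1\ell}.\tag{3.2}$$

(a) Let $\lambda_i(y)$ be the eigenvalues of $\Sigma(y)$, and put
$$\Phi(y)=\Big(\sum_i\big(|\log\lambda_i(y)|-\log2\big)_+^2\Big)^{1/2}.$$
We have $\partial_e\Sigma=H_e/s$. Along a line with direction $e$, the derivatives of the $\log\lambda_i$ are the diagonal entries of $\Sigma^{-1/2}(\partial_e\Sigma)\Sigma^{-1/2}$ in an eigenbasis. By (3.1) and $\Sigma\preceq s\,\mathrm{Id}$, the function $\Phi$ is $C/\sqrt s$-Lipschitz.

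The Poincaré constant of $\mu^s$ is at most $C_*+s$, and $\mu^s(\Phi=0)\ge\frac34$ by (3.2). Thus $\int\Phi^2d\mu^s\le C$. Since $\dim\mathcal E\le C\Phi^2$, (a) follows.

(b) It suffices to treat $X_0=X\sim\mu$. Indeed, we may realize $X$ so that it equals $X_0$ when an independent fair coin shows heads. We then reveal the coin, and reveal $Z$ only on heads. This costs at most $\log2$ additional information.

Take $t=1/s=1/(C_1\ell)$, with $(B_t)$ independent of $(X,Z)$, and write
$$X=(X-a_t)+(a_t-a_{t\wedge T})+a_{t\wedge T}.$$
For the first term, (2.9) gives
$$\mathbb E\big|\mathbb E[X-a_t|Y,Z]\big|^2\le2sI(X;Z|Y)\le2sI(X;Z).$$
The second term has second moment at most $\mathbb E[\mathbf 1_{T\le t}\operatorname{tr}\Sigma_T]\le1$. The third satisfies $\mathbb Ee^{\theta\cdot a_{t\wedge T}}\le e^{2t|\theta|^2}$, so the variational formula gives $\mathbb E|\mathbb E[a_{t\wedge T}|Z]|^2\le8tI(X;Z)$. ∎

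## 4. Covering numbers

The next lemma says that, after smoothing, a translation costs no more entropy than an exponential tilt, up to constants.

**Lemma 5.** *Let $s\ge4C_*$ and $Y\sim\mu^s$. Put $\varphi(z)=\mathbb E[U(Y+z)-U(Y)]$. Then $\varphi(z/4)\le3\Lambda^*(z)$ for all $z$.*

*Proof.* We show that $\varphi(z/2)\le3\Lambda^*(2z)$. The domain of $\Lambda$ is open, by log-concavity. Hence $\theta\cdot z-\Lambda(\theta)-s|\theta|^2/2$ attains its maximum at a critical point $\theta$. There $z=m+s\theta$, where $m$ is the mean of the tilt $\nu\propto e^{\theta\cdot x}\mu$. The maximum is nonnegative, so
$$\theta\cdot z\le2\theta\cdot z-\Lambda(\theta)\le\Lambda^*(2z).\tag{4.1}$$

Put $R(y,w)=U(y+w)-U(y)-w\cdot\nabla U(y)$. This function is convex in $w$ and satisfies $0\le R\le|w|^2/2s$. Also $\varphi(z)=\mathbb ER(Y,z)$.

Start from any coupling $(X_0,X_0')$ of $\mu$ and $\nu$. Given $(X_k,X_k')$, put
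$$v_k=X_k'-X_k,\qquad w_k=v_k+s\theta,\qquad Y_k=X_k+\sqrt sG_k .$$
Draw $(X_{k+1},X'_{k+1})$ from the $W_2$-optimal coupling of $\mu_{Y_k}$ and $\mu_{Y_k+w_k}$. Since $\nu_y=\mu_{y+s\theta}$, the marginals remain $\mu$ and $\nu$. In particular $\mathbb Ev_k=m$.

The conditional mean of $v_{k+1}$ given the past is $\delta_k=b(Y_k+w_k)-b(Y_k)$. The two relative entropies between $\mu_{Y_k}$ and $\mu_{Y_k+w_k}$ add up to $w_k\cdot\delta_k/s$. So (2.9) gives $\mathbb E|v_{k+1}|^2\le\mathbb E\,w_k\cdot\delta_k$. Define
$$\eta_k=\mathbb E\,w_k\cdot(w_k-\delta_k),\qquad \Gamma=2s\,\theta\cdot m+s^2|\theta|^2 .$$
Then
$$s\,\mathbb ER(Y_k,w_k)\le\eta_k,\qquad\mathbb E|v_{k+1}-w_k|^2\le\eta_k,\qquad\eta_k\le\mathbb E|v_k|^2-\mathbb E|v_{k+1}|^2+\Gamma .$$
The first inequality uses (2.10) and the convexity of $U$. By the third, the Cesàro averages of $\eta_k$ have upper limit at most $\Gamma$.

Let $h(Y_k)=\mathbb E[v_k|Y_k]-m$ and $\alpha_k=\|h(Y_k)\|_2$. Given the past, $X_{k+1}$ has law $\mu_{Y_k}$. Therefore
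$$\mathbb E[v_k-m|X_{k+1}]=(h*\gamma_s)(X_{k+1}).$$
Each coordinate satisfies $|\nabla(h_i*\gamma_s)|^2\le s^{-1}h_i^2*\gamma_s$. By (2.4), the displayed conditional expectation has $L^2$ norm at most $\sqrt{C_*/s}\,\alpha_k\le\alpha_k/2$. Since $v_{k+1}-v_k$ is the centered version of $v_{k+1}-w_k$, we get
$$\alpha_{k+1}\le\alpha_k/2+\sqrt{\eta_k}.$$
Thus $\alpha_{k+1}^2\le\alpha_k^2/2+2\eta_k$, and the averages of $\alpha_k^2$ have upper limit at most $4\Gamma$.

Finally, $z=\mathbb E[w_k|Y_k]-h(Y_k)$. Convexity of $R$ gives
$$\varphi(z/2)\le\frac{\eta_k}{2s}+\frac{\alpha_k^2}{4s}.$$
Averaging over $k$ yields $\varphi(z/2)\le3\Gamma/2s\le3\theta\cdot z$. Now apply (4.1). ∎

Let $N(T,r)$ be the least number of Euclidean balls of radius $r$, centered in $T$, that cover $T$.

**Lemma 6.** *For $p\ge1$,*
$$\log N\big(\mathcal C_p,\,Cp\sqrt{\ell/h}\big)\le h\qquad(0<h\le p),$$
$$\log N\big(\mathcal K_p,\,Cp\sqrt{\ell/h}\big)\le h\qquad(0<h\le p\ell).$$

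*Proof.* For the first bound we may assume that $\mu$ is symmetric. Indeed, let $\tilde\mu$ be the law of $(X-X')/\sqrt2$, with $X'$ an independent copy of $X$. Since $\Lambda\ge0$, we have $\mathcal C_p(\mu)\subset\sqrt2\,\mathcal C_p(\tilde\mu)$.

Let $T$ be $\mathcal C_p$ or $\mathcal K_p$, and let $h\ge\ell$ be in the stated range. Take $s=C_1\ell$ and $Y\sim\mu^s$. Let $\tau$ be independent of $Y$, with density $2(1-\tau)$ on $[0,1]$. We claim that, for a universal $a>0$,
$$\mathbb E|P(Y+\tau z)z|^2\le Csh\qquad\text{for all }z\in T':=a\tfrac hp\,T.\tag{4.2}$$

For $T=\mathcal C_p$, take $a=\frac14$. Then $\Lambda^*(4z)\le h$ by convexity. Lemma 5, Taylor's formula and (2.10) give
$$3h\ge\varphi(z)=\tfrac12\mathbb E\langle\nabla^2U(Y+\tau z)z,z\rangle\ge\frac1{4s}\mathbb E|P(Y+\tau z)z|^2 .$$

For $T=\mathcal K_p$, take $a=c_0C_1$. Then $\theta=z/s$ lies in $c_0\mathcal K_{h/\ell}$. By (2.2), Jensen's inequality and Taylor's formula,
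$$\frac h\ell\ge\Lambda(\theta)\ge\mathbb E\log\int e^{\theta\cdot x}d\mu_Y=\tfrac12\mathbb E\langle\Sigma(Y+\tau z)\theta,\theta\rangle\ge\tfrac18\mathbb E|P(Y+\tau z)\theta|^2 .$$
This proves (4.2).

Put $r=M\sqrt{sh}$, where $M$ is a large universal constant. Let $z$ be uniform on a maximal $r/4$-separated subset $\mathcal S$ of $T'\cap rB$, independently of $(Y,\tau)$. Let $O=(\tau,Y+\tau z)$. By (2.8), $I(z;O)\le r^2/2s$.

By (4.2) and Lemma 4(a), with probability at least $\frac12$ the point $z$ is within $r/20$ of $\mathcal E(Y+\tau z)$ and this subspace has dimension at most $m=CM^2h$. By a volume estimate, at most $15^m$ points of $\mathcal S$ are that close to such a subspace. So $O$ determines a list of at most $15^m$ points that contains $z$ with probability at least $\frac12$. Fano's inequality gives
$$\tfrac12\log(|\mathcal S|/15^m)\le I(z;O)+\log2 .$$
After rescaling, with $r_h=(M\sqrt{C_1}/a)\,p\sqrt{\ell/h}$, we obtain
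$$\log N(T\cap r_hB,\ r_h/4)\le Ch.$$

Since $T$ is symmetric and convex, $N(T,r)\le N(T,2r)\,N(T\cap rB,r/4)$. We have $2r_h=r_{h/4}$. For $M$ large, we also have $T\subset r_hB$ whenever $h<\ell$. Iterating over $h,h/4,h/16,\dots$ gives $\log N(T,r_h)\le C'h$. Replace $h$ by $h/C'$. ∎

## 5. From concentration to data processing

Say that $(\mathrm P_\beta)$ holds if, for every admissible $\mu$, every $p\ge1$ and every Borel set $A$ with $\mu(A)\ge e^{-p}$, there is $z\in\mathcal C_{2p}$ such that
$$\mu\{x:\operatorname{dist}(x+z,A)\le\beta\sqrt p\}\ge\tfrac34 .$$
Two sets of measure at least $\frac34$ intersect. So $(\mathrm P_\beta)$ implies
$$\operatorname{dist}(A-A',\ \mathcal C_{2p}-\mathcal C_{2p})\le2\beta\sqrt p\qquad\text{if }\mu(A),\mu(A')\ge e^{-p}.\tag{5.1}$$

**Lemma 7.** *Assume $(\mathrm P_\beta)$ with $\beta^2\ge\ell$. Put $S=C_2\beta^2$, with $C_2$ sufficiently large. Every admissible $\mu$ has the following properties.*

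*(a) Let $p\ge1$ and $D(\nu\|\mu)\le p$. There are $X\sim\mu$, $X'\sim\nu$, and a discrete variable $N$ of Shannon entropy at most $Cp$, such that $v=X'-X$ satisfies $\mathbb E|v-\mathbb E[v|N]|^2\le CSp$.*

*(b) For every pair $(X_0,Z)$ with $\operatorname{law}X_0\le2\mu$,*
$$I(X_0+\sqrt SG;Z)\le\tfrac12I(X_0;Z)+C.\tag{5.2}$$

*Proof.* By Lemma 6, for each $j\ge0$ the set $\mathcal C_{2^{j+1}}-\mathcal C_{2^{j+1}}$ has a $C\sqrt{2^j\ell}$-net $\mathcal N_j$ with $\log|\mathcal N_j|\le2^j/50$. Define a probability measure $\pi$ and a continuous nonnegative cost $\kappa$ by
$$\pi=\sum_{j\ge0}2^{-j-1}\operatorname{Unif}(\mathcal N_j),\qquad\kappa(v)=\min_z\Big\{\frac{|v-z|^2}{2S}+\log\frac1{\pi(\{z\})}\Big\}.$$
Apply (5.1) at the level $2^j\in[p,2p)$. For $C_2$ large, any two sets of measure at least $e^{-p}$ contain points $x$ and $x'$, respectively, with
$$\kappa(x-x')\le p/8+C.\tag{5.3}$$

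We claim that the corresponding transport cost satisfies
$$\mathcal T_\kappa(\nu,\mu)\le\tfrac12D(\nu\|\mu)+C.\tag{5.4}$$
Let $f,g$ be bounded continuous functions with $f(x)-g(x')\le\kappa(x-x')$. Let $f_p$ be the upper $e^{-p}$-quantile of $f$ under $\mu$, and $g_p$ the lower $e^{-p}$-quantile of $g$. By (5.3),
$$f_p-g_{p'}\le(p+p')/8+C\qquad(p,p'\ge1).$$
Put $L=\sup_{p\ge1}(f_p-p/8)$. Then $f_p\le L+p/8$ and $g_p\ge L-p/8-C$ for all $p\ge1$. Integrating these tail bounds gives
$$\tfrac12\log\int e^{2f}d\mu\le L+C,\qquad\int g\,d\mu\ge L-C .$$
Hence $\int f\,d\nu-\int g\,d\mu\le\frac12D(\nu\|\mu)+C$. Kantorovich duality gives (5.4).

For (a), take an optimal coupling in (5.4), and let $N$ be a minimizing $z$ in the definition of $\kappa(v)$. Its entropy is at most $\mathbb E\log(1/\pi(\{N\}))\le Cp$, and $\mathbb E|v-N|^2\le CSp$.

For (b), observe that $D(\delta_x*\gamma_S\|\delta_{x'}*\pi*\gamma_S)\le\kappa(x-x')$. By joint convexity,
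$$D(\nu*\gamma_S\|\mu*\pi*\gamma_S)\le\mathcal T_\kappa(\nu,\mu).$$
Apply this and (5.4) to $\nu=\operatorname{law}(X_0|Z)$, take expectations, and use (2.6) on both sides. ∎

## 6. The main step

The next proposition says that if two measures are far apart, then much of the displacement between them can be predicted from little information.

**Proposition 8.** *Let $0<\varepsilon\le\frac14$, $S\ge C_1\varepsilon^{-6}\ell$ and $q\ge1$. Let $\mu$ be admissible and satisfy (5.2). Suppose that*
$$\operatorname{law}X_0\le2\mu,\qquad\operatorname{law}X_1\le e^q\mu,$$
*and that $v=X_1-X_0$ satisfies $|v|^2\le Sq$ almost surely. Then there is a random variable $Z$, built from $(X_0,X_1)$ and independent noise, such that $I(X_0,X_1;Z)\le C\varepsilon^{-16}q$ and*
$$W_1(\operatorname{law}X_0,\operatorname{law}X_1)\le C\varepsilon\sqrt{Sq}+\mathbb E\big|\mathbb E[v|Z]\big| .$$

*Proof.* Put
$$s=\varepsilon^2S,\qquad s'=\varepsilon^6S,\qquad\sigma=\varepsilon^9/\sqrt q .$$
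Then $s\ge C_1\ell$ and $s'\ge1$. Let $F$ be a $1$-Lipschitz function for which $\mathbb EF(X_1)-\mathbb EF(X_0)$ equals the $W_1$ distance. Using posteriors at noise level $s$, define
$$f(y)=\int F\,d\mu_y,\qquad u=\nabla f .$$

**Step 1. Pointwise bounds.** For every $y$,
$$|u(y)|\le1,\qquad|P(y)\nabla u(y)|\le C/s,\qquad|\nabla^2u(y)|\le6/s.\tag{6.1}$$

To prove this, work under $\mu_y$ and put $\xi=x-b(y)$. The derivatives of $f$ are mixed cumulants:
$$\nabla f=s^{-1}\operatorname{Cov}(F,\xi),\qquad\nabla^2f=s^{-2}\operatorname{Cov}(F,\xi\otimes\xi),\qquad\langle\nabla^3f,T\rangle=s^{-3}\operatorname{Cov}(F,Q_T).$$
Here $T$ is a symmetric $3$-tensor and
$$Q_T=\sum_{i,j,k}T_{ijk}(\xi_i\xi_j\xi_k-3\Sigma_{ij}\xi_k).$$
Since $\operatorname{Var}F\le s$ and $\Sigma\preceq s\,\mathrm{Id}$, we have $|u|\le1$. For $|M|=1$, (2.5) gives
$$\operatorname{Var}\langle\xi,PM\xi\rangle\le C|\Sigma^{1/2}PM\Sigma^{1/2}|^2\le4Cs,$$
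which proves the second bound. Finally, $\nabla Q_T$ and $\nabla^2Q_T$ have mean zero. Three applications of the Poincaré inequality give $\operatorname{Var}Q_T\le36s^3|T|^2$, which proves the third.

**Step 2. Definition of $Z$.** By (2.9) and (2.11),
$$|\mathbb EF(X_i)-\mathbb Ef(X_i+\sqrt sG)|\le\sqrt{2sq}\qquad(i=0,1).$$
By the mean value theorem, there is therefore $\tau\in[0,1]$ such that
$$W_1(\operatorname{law}X_0,\operatorname{law}X_1)\le3\varepsilon\sqrt{Sq}+\mathbb E\,u(Y)\cdot v,\tag{6.2}$$
where
$$Y'=X_0+\tau v+\sqrt{s-s'}\,G_0,\qquad Y=Y'+\sqrt{s'}\,G_1 .$$
Define
$$Z=u(Y)+\sigma G_2,\qquad I_*=I(Y;Z),\qquad I_{\rm loc}=I(Y;Z|Y').$$
By (2.8), $I_*$ is finite.

**Step 3. Local information.** We show that
$$I_{\rm loc}\le C\varepsilon^{-10}q.\tag{6.3}$$
Let $\tilde Y=Y'+\sqrt{s'}G_3$, $\tilde P=P(\tilde Y)$ and $w=u(Y)-\mathbb E[u(Y)|Y']$. Conditioning also on $\tilde Y$ does not change $I_{\rm loc}$. The Gaussian Poincaré inequality, used twice, and (6.1) give
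$$\begin{aligned}\mathbb E|\tilde Pw|^2&\le s'\,\mathbb E|\tilde P\nabla u(Y)|^2\\&\le2s'\Big(\mathbb E|\tilde P\nabla u(\tilde Y)|^2+\mathbb E|\nabla u(Y)-\nabla u(\tilde Y)|^2\Big)\\&\le\frac{Cs'(1+s')}{s^2}\le C\varepsilon^8 .\end{aligned}$$
The vector $\tilde Y-\tau v$ has law at most $2\mu^s$. So Lemma 4(a) gives $\mathbb E\dim\mathcal E(\tilde Y)\le C\varepsilon^{-2}q$.

Given $(Y',\tilde Y)$, apply the determinant bound in (2.8). Then apply Hadamard's inequality in an orthonormal basis adapted to $\mathcal E(\tilde Y)$. Use $\log(1+x)\le\sqrt x$ for the basis vectors in $\mathcal E(\tilde Y)$, and $\log(1+x)\le x$ for the others. The conditional covariance of $w$ has trace at most $1$, so
$$I_{\rm loc}\le\frac{\mathbb E\sqrt{\dim\mathcal E(\tilde Y)}}{2\sigma}+\frac{\mathbb E|\tilde Pw|^2}{2\sigma^2}\le C\varepsilon^{-10}q .$$

**Step 4. Global information.** Define
$$O_1=X_0+\sqrt SG_4,\qquad O_2=\sqrt{s-s'}\,G_0+\sqrt SG_5,\qquad O_3=\tau v+\sqrt SG_6 .$$
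Their sum $Y''$ is $Y'$ plus independent Gaussian noise of variance $3S$. By the chain rule,
$$I_*=I(Y'';Z)+I(Y';Z|Y'')+I_{\rm loc}.\tag{6.4}$$

*The first term.* By (5.2), $I(O_1;Z)\le\frac12I_*+C$. Apply (2.7) and Talagrand's Gaussian transport inequality to the law of $G_0$ given $(Z,X_0)$. This gives
$$I(O_2;Z|O_1)\le I(O_2;Z,X_0)\le\frac sS\,I(G_0;Z,X_0)\le\varepsilon^2I_*,$$
where the last step uses the independence of $G_0$ and $X_0$. By (2.8),
$$I(O_3;Z|O_1,O_2)\le I(O_3;v)\le q/2 .$$
Adding these bounds,
$$I(Y'';Z)\le\tfrac9{16}I_*+Cq.\tag{6.5}$$

*The second term.* Put $\mu'=\mu^{s-s'}$, which is log-concave. Let $k(z|y')$ be the conditional density of $Z$ given $Y'=y'$. Apply (2.6) conditionally on $Y''$, and then (2.11) for $\mu'$ at noise level $3S$:
$$\begin{aligned}I(Y';Z|Y'')&\le\frac{3S}2\,\mathbb E\,J(\operatorname{law}(Y'|Z)\|\mu')\\&=\frac{3S}2\Big(J(\operatorname{law}Y'\|\mu')+\mathbb E|\nabla_{y'}\log k(Z|Y')|^2\Big).\end{aligned}$$
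The cross term vanishes because $\nabla_{y'}\log k(Z|Y')$ has mean zero given $Y'$. In fact,
$$\nabla_{y'}\log k(Z|Y')=\mathbb E[G_1|Y',Z]/\sqrt{s'} .$$
By (2.3) for the standard Gaussian measure, its second moment is at most $2I(G_1;Z|Y')/s'=2I_{\rm loc}/s'$.

To bound the remaining Fisher information, put $s''=(s-s')/2\ge s/4$. By (2.7) and $\operatorname{law}X_0\le2\mu$,
$$D\big(\operatorname{law}(X_0+\tau v)*\gamma_{s''}\,\big\|\,\mu^{s''}\big)\le\log2+\frac{Sq}{2s''}\le C\varepsilon^{-2}q .$$
Then (2.12) gives $J(\operatorname{law}Y'\|\mu')\le C\varepsilon^{-2}q/s$. Consequently,
$$I(Y';Z|Y'')\le C\varepsilon^{-4}q+3\varepsilon^{-6}I_{\rm loc}.\tag{6.6}$$
Combining (6.3)–(6.6) yields $I_*\le C\varepsilon^{-16}q$.

**Step 5. Conclusion.** Data processing gives $I(X_0,X_1;Z)\le I_*$. Let $\hat u=\mathbb E[u(Y)|Z]$. Then $|\hat u|\le1$, and by (2.8),
$$\mathbb E|u(Y)-\hat u|^2\le2\sigma^2I_*\le C\varepsilon^2 .$$
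Therefore
$$\mathbb E\,u(Y)\cdot v\le\mathbb E\big|\mathbb E[v|Z]\big|+C\varepsilon\sqrt{Sq}.$$
Insert this in (6.2). ∎

## 7. Proof of Theorem 1

Let $\mu$ be admissible, $p\ge1$ and $\mu(A)\ge e^{-p}$.

**Choice of the translation.** Let $K\ge3$. By Lemma 6, $\mathcal C_{Kp}$ has an $r$-net of at most $e^p$ points, where
$$r=CK\sqrt{p\ell}.$$
One of the closed Voronoi cells $V$ of this net satisfies $\mu(A\cap V)\ge e^{-2p}$. Put
$$\nu=\mu(\,\cdot\,|A\cap V),\qquad z=b(\nu).$$
By (2.3), $z\in\mathcal C_{2p}$.

The cell $V$ is convex, and every point of $V\cap\mathcal C_{Kp}$ is within $r$ of its center. So for every probability measure $\rho$,
$$\rho(V)=1\ \text{ and }\ D(\rho\|\mu)\le Kp\quad\Longrightarrow\quad|b(\rho)-z|\le2r.\tag{7.1}$$
Apply this to $\nu$ conditioned on a half-space. For each unit vector $e$, we get
$$\nu\{x:|e\cdot(x-z)|>2r\}\le2\exp(-(K-2)p).\tag{7.2}$$

**A starting value.** Take $K=3+\log(4n)$ and apply (7.2) to the coordinate vectors. It shows that $A$ has a point within $2r\sqrt n$ of $z$. Also $|X|\le2\sqrt n$ with probability at least $\frac34$. Thus $(\mathrm P_\beta)$ holds for some finite $\beta$ depending only on $n$.

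**Halving $\beta$.** Let $\varepsilon>0$ be smaller than a suitable universal constant, and take $K=\varepsilon^{-17}$. The constants below do not depend on $\varepsilon$.

Assume $(\mathrm P_\beta)$ with $\beta\ge C\varepsilon^{-17}\sqrt\ell$, and let $S=C_2\beta^2$. For $C$ large, $r\le\sqrt{Sp}$ and $S\ge C_1\varepsilon^{-6}\ell$. Let $e$ be a unit vector with $z\in\mathbb Re$.

Take $X\sim\mu$, $X'\sim\nu$ and $N$ from Lemma 7(a). By Lemma 4(b), $\mathbb E|\mathbb E[X|N]|^2\le C\ell p$. By (2.6), Markov's inequality and (7.1),
$$|\mathbb E[X'|N]-z|\le2r$$
with probability at least $1-C/K$. Combining these facts with Lemma 7(a) and (7.2), the event
$$|X'-X-z|\le C\sqrt{Sp},\qquad|e\cdot(X'-z)|\le2r,\qquad|e\cdot X|\le10\tag{7.3}$$
has probability at least $\frac9{10}$. Let $(X_0,X_1)$ be $(X,X')$ conditioned on this event. Then $X_1\in A\cap V$, and
$$\operatorname{law}X_0\le\tfrac{10}9\mu,\qquad\operatorname{law}X_1\le e^{3p}\mu .$$

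Let $\Pi$ be the orthogonal projection onto $e^\perp$, and put $\bar v=\Pi(X_1-X_0)$. Since $\Pi z=0$, we have $|\bar v|^2\le Sq$ with $q=Cp$. We claim that
$$W_1(\operatorname{law}\Pi X_0,\operatorname{law}\Pi X_1)\le C\varepsilon\sqrt{Sp}+Cr.\tag{7.4}$$

This is trivial in dimension one. Otherwise the image of $\mu$ under $\Pi$ is admissible, so it satisfies (5.2). Proposition 8, applied to $(\Pi X_0,\Pi X_1)$, provides $Z$ with $I(X_0,X_1;Z)\le C\varepsilon^{-16}p$. Write
$$\mathbb E[\bar v|Z]=\Pi\big(\mathbb E[X_1|Z]-z\big)-\Pi\,\mathbb E[X_0|Z].$$
By (2.6), Markov's inequality and (7.1), the first term has norm at most $2r$ outside an event of probability $C\varepsilon^{-16}/K=C\varepsilon$. On that event we use $|\bar v|\le\sqrt{Sq}$. Lemma 4(b) bounds the second term. Thus
$$\mathbb E\big|\mathbb E[\bar v|Z]\big|\le2r+C\varepsilon\sqrt{Sp}+C\varepsilon^{-8}\sqrt{p\ell},$$
and (7.4) follows from Proposition 8.

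By (7.3), the $e$-coordinates of $X_0+z$ and $X_1$ differ by at most $2r+10$ under any coupling. Therefore
$$\mathbb E\operatorname{dist}(X_0+z,A)\le W_1(\operatorname{law}(X_0+z),\operatorname{law}X_1)\le C_3\big(\varepsilon\beta+\varepsilon^{-17}\sqrt\ell\big)\sqrt p .$$
Use Markov's inequality, $\operatorname{law}X_0\le\frac{10}9\mu$ and $(\frac9{10})^2>\frac34$. We obtain $(\mathrm P_{\beta'})$ with
$$\beta'=10C_3\big(\varepsilon\beta+\varepsilon^{-17}\sqrt\ell\big).$$

Now fix a universal $\varepsilon$ with $10C_3\varepsilon\le\frac14$. Then $(\mathrm P_\beta)$ implies $(\mathrm P_{\beta/2})$ whenever $\beta\ge C\sqrt\ell$. Iterating from the starting value proves Theorem 1. ∎

**Sharpness.** Let $\mu$ have density $2^{-n}e^{-\sum|x_j|}$, which is isotropic up to a factor $\sqrt2$. Fix $L\ge1$ and put
$$p=\frac{\log n}{4L},\qquad A=\{x:\max_jx_j\ge\log n+p-2\}.$$
For large $n$, $\mu(A)\ge e^{-p}$.

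The one-dimensional Cramér transform is at least $(|t|/2-\log\frac43)_+$. So if $\Lambda^*(z)\le Lp$, then every $z_j$ is at most $\frac12\log n+1$, and at most $9L$ of them exceed $p/4$. Uniformly in such $z$, with probability tending to one,
$$\max_j(X_j+z_j)\le\log n+p/2 .$$
On this event $\operatorname{dist}(X+z,A)\ge p/2-2\ge c\sqrt{p\ell/L}$.

## 8. Proofs of Theorem 2 and Corollary 3

By linear invariance we may assume that $\mu$ is isotropic.

**Lemma 9.** *If $p\ge1$ and $D(\nu\|\mu)\le p$, there is a coupling $X\sim\mu$, $X'\sim\nu$ with*
$$\mathbb E\|X'-X\|_{Z_p}\le C\ell^{2/3}.$$
*In particular, if $\mu(A),\mu(A')\ge e^{-p}$, then $A-A'$ meets $C\ell^{2/3}Z_p$.*

*Proof.* Lemma 7(a) now holds with $S=C\ell$. Take its coupling, and put $m=\mathbb E[v|N]$ and $w=v-m$. Then $\mathbb E|w|^2\le Cp\ell$. For any discrete variable $N'$ of entropy at most $h$, (2.3) and (2.6) give
$$\mathbb E\big\|\mathbb E[v|N']\big\|_{Z_p}\le C(1+h/p).\tag{8.1}$$
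In particular $\mathbb E\|m\|_{Z_p}\le C$.

Choose $\theta\in\mathcal K_p$ measurably so that $\theta\cdot w=p\|w\|_{Z_p}$. Take the net of $\mathcal K_p$ from Lemma 6 with $h=p\ell^{2/3}$, and let $\theta_0$ be a net point nearest to $\theta$. Then $|\theta-\theta_0|\le C\sqrt p\,\ell^{1/6}$, so
$$\mathbb E(\theta-\theta_0)\cdot w\le Cp\ell^{2/3}.$$
By (8.1) with $N'=\theta_0$,
$$\mathbb E\,\theta_0\cdot w\le p\,\mathbb E\big\|\mathbb E[v|\theta_0]\big\|_{Z_p}+p\,\mathbb E\|m\|_{Z_p}\le Cp\ell^{2/3}.$$
This proves the first assertion. For the second, couple both $\mu(\cdot|A)$ and $\mu(\cdot|A')$ to $\mu$ and use the triangle inequality. ∎

**Proof of CI.** We use displacement convexity in normed spaces [Oh]. Let $\|\cdot\|$ be a norm that is smooth away from the origin and has a strongly convex square. Let $(X_0,X_1)$ be optimal for the cost $\|x-y\|^2$, with compactly supported, absolutely continuous marginals. Then the relative entropy of $(1-\tau)X_0+\tau X_1$ with respect to Lebesgue measure is convex in $\tau$. The same holds with respect to $\mu$, since its potential is convex.

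Let $\mu(A)\ge\frac12$, $p\ge2$ and $\beta=C\ell^{2/3}$ with $C$ large. Let $A'$ be the complement of $A+\beta Z_p$. We may assume that $\mu(A')=e^{-q}>0$. Lemma 9 and (2.1) force $q>p+2$.

Choose a norm $\|\cdot\|$ as above, within a factor $2$ of $\|\cdot\|_{Z_q}$. Take the coupling of $\mu(\cdot|A')$ and $\mu$ from Lemma 9. Condition it on an event of probability at least $\frac12$ on which both points are bounded and their distance is at most $M=C\ell^{2/3}$. Replace the result by the optimal coupling, for the cost $\|x-y\|^2$, with the same marginals.

Now condition on the distance being at most $2M$. This event has probability at least $\frac34$, and conditioning preserves optimality. We obtain an optimal pair with
$$X_0\in A',\qquad\|X_1-X_0\|\le2M,\qquad\operatorname{law}X_0\le3e^q\mu,\qquad\operatorname{law}X_1\le3\mu .$$

Take $\tau=(p+2)/q$. By (2.1), the point $(1-\tau)X_0+\tau X_1$ lies in
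$$A'+4M\tau Z_q\subset A'+\beta Z_p\subset\mathbb R^n\setminus A .$$
Its entropy relative to $\mu$ is at most $(1-\tau)q+\log3\le q-p$. Hence $1-\mu(A)\ge e^{p-q}=e^p\mu(A')$, which is $\mathrm{CI}(\beta)$.

**Proof of IC.** Latała and Wojtaszczyk [LW, Section 3] proved the following. If a symmetric isotropic log-concave measure satisfies $\mathrm{CI}(\beta)$ and Cheeger's inequality with constant $1/\gamma$, then it satisfies $\mathrm{IC}(C\max(\beta,\gamma))$. By the isoperimetric form of the KLS theorem [BKL], we may take $\gamma\le C$.

**Proof of the modified log-Sobolev inequality.** Put $\kappa=\Lambda^*(\cdot/\beta)$, where $\beta=C\ell^{2/3}$ is the IC constant. By Jensen's inequality and Kantorovich duality, $\mathrm{IC}(\beta)$ gives $\mathcal T_\kappa(\nu,\mu)\le D(\nu\|\mu)$ for all $\nu$.

Normalize $f$ so that $\nu=e^f\mu$ is a probability measure. For $\eta>0$, consider the cost
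$$\kappa_\eta=\big(\Lambda(\beta\,\cdot)+\eta|\cdot|^2\big)^*+\eta|\cdot|^2 .$$
It is finite, even, strictly convex and superlinear. It satisfies
$$\kappa_\eta\le\kappa+\eta|\cdot|^2,\qquad\kappa_\eta^*\le\Lambda(\beta\,\cdot)+\eta|\cdot|^2 .$$
Let $T$ be the $\kappa_\eta$-optimal map from $\nu$ to $\mu$. For a convex potential, the above-tangent lemma [BK, Lemma 5.1] states that
$$D(\nu\|\mu)\le\int(x-T(x))\cdot\nabla f(x)\,d\nu(x).$$
By Young's inequality, the right side is at most
$$\tfrac12\mathcal T_{\kappa_\eta}(\nu,\mu)+\tfrac12\int\kappa_\eta^*(2\nabla f)\,d\nu\le\tfrac12D(\nu\|\mu)+\tfrac12\int\Lambda(2\beta\nabla f)\,d\nu+O(\eta).$$
Letting $\eta\to0$ completes the proof of Theorem 2. ∎

**Proof of Corollary 3.** In isotropic coordinates, $\sigma_q=\max_{Z_q}\|\cdot\|$ and $Z_2=B$. Let $m$ be a median of $F$. Apply (5.1) with $\beta=C\sqrt\ell$, together with (2.3), to a sublevel set and a superlevel set of $F$. Apply Lemma 9 to the same sets. For every $q\ge1$, we get
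$$\mathbb P\Big(|F(X)-m|>C\min\big\{\sigma_q+\sigma_2\sqrt{q\ell},\ \ell^{2/3}\sigma_q\big\}\Big)\le2e^{-q}.$$
Since $\sigma_q\le C(q/p)\sigma_p$ for $q\ge p$, integration gives the moment bound.

The KLS theorem also gives $\|F(X)-\mathbb EF(X)\|_p\le Cp\sigma_2$. Under the assumption $\sigma_p\le Kp^{1/\alpha}$, it follows that
$$\|F(X)-\mathbb EF(X)\|_p\le CK\big(p^{1/\alpha}+\min\{p,\sqrt{p\ell}\}\big)\le CK\ell^{1-1/\alpha}p^{1/\alpha}.$$
Thus the $r$-neighbourhood of any set of measure at least $\frac12$ has measure at least $1-e^{-(r/R)^\alpha}$, where $R=CK\ell^{1-1/\alpha}$. For log-concave measures, E. Milman's theorem [Mi, Theorem 1.1] turns this concentration bound into $\mathcal I_\mu(t)\ge cR^{-1}t\log^{1-1/\alpha}(1/t)$ for $t\le\frac12$. ∎
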